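\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amsfonts,amscd,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\can}{\operatorname{\sf can}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Illusie--Raynaud theory for smooth and proper DG categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

Let $X$ be a smooth proper variety over a perfect field $k$ of
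characteristic $p>0$, and let $W=W(k)$, $K=W[1/p]$. The Hodge--Witt
cohomology groups $H^j(X,W\Omega^i)$ need not be finitely generated
over $W$; this fails already for a supersingular K3 surface. A theorem
of Illusie and Raynaud \cite{IR} describes the failure exactly: each
complex
$$
\begin{CD}
H^j(X,W\mathcal{O}) @>{d}>> H^j(X,W\Omega^1) @>{d}>>
H^j(X,W\Omega^2) @>{d}>> \dots
\end{CD}
$$
is a {\em coherent} module over the Cartier--Dieudonn\'e--Raynaud
ring. Thus it is built out of finitely generated $W$-modules and a
finite number of standard two-term torsion complexes called
dominoes. The numbers of dominoes obey a duality law found by Ekedahl
\cite{E1}, and they measure the gap between the Newton and the Hodge
polygon of $X$, see \cite{Cr}, \cite{E2}.

Hesselholt \cite{He} identified the de Rham--Witt complex of a smooth
commutative $k$-algebra with the homotopy groups of the spectrum
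$TR$. These groups, with their operators $F$, $V$ and $d$, are defined
for any DG category $\C$ over $k$. So one can ask whether
$TR_\bullet(\C)$ is coherent for every smooth and proper $\C$.

Several results point in this direction. Antieau and Nikolaus
\cite{AN} proved that only finitely many of the groups $TR_n(\C)$ are
non-zero. The groups $TP_n(\C)$ are finitely generated by a theorem of
Blumberg and Mandell \cite{BM}, and so are the groups $TC_n(\C)$ when
$k$ is finite \cite{AMN}. Coherence itself was proved by Antieau and
Bragg \cite[Proposition 4.4]{AB} for the category of perfect complexes
on a smooth proper scheme. They deduce it from \cite{IR} by Zariski
descent, which has no counterpart for a general $\C$. As far as we
know, the general case has remained open, and it was not even known
that $TR_n(\C)\otimes K$ is finite-dimensional.

\medskip

We prove that $TR_\bullet(\C)$ is coherent for every smooth and proper
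DG category $\C$ and every $p$ (Theorem~\ref{main}). In particular,
the torsion in $TR_n(\C)$ is killed by a power of $p$, and the
quotient by it is finitely generated. Hence $\C$ has well-defined {\em
domino numbers} $t_n$, and $TR_n(\C)\otimes K$ has a finite multiset
$\Sigma_n\subset[0,1)$ of Frobenius slopes.

We then extend the main numerical results of the commutative theory to
these invariants. The spaces $TR_n(\C)\otimes K$ are the pieces of the
slope decomposition of $TP(\C)\otimes K$ (Theorem~\ref{slope}). If
$h_n=\dim HH_n(\C/k)$, then
$$
t_n+\sum_{j\geq 0}\ \sum_{\lambda\in\Sigma_{n-2j}}(j+1-\lambda)
\ \leq\ \sum_{j\geq 0}(j+1)h_{n-2j},
$$
with equality when $TP(\C)$ has the largest possible rank
(Theorem~\ref{polygon}). This contains a non-commutative form of
Mazur's inequality \cite{Ma} between the Newton and the Hodge
polygon. Finally, we have the duality
$$
t_n=t_{-n-4}
$$
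of Theorem~\ref{dual}.

The finiteness argument uses little about $\C$. Degree by degree, it
works as soon as $THH(\C)$ is bounded below and each Hochschild
homology group is finite-dimensional. It therefore also covers all
finite-dimensional algebras and all proper schemes, however singular.

Our tool is the spectrum of homotopy orbits of the circle acting on
$TR$. Its homotopy groups are finitely generated over the Noetherian
ring $W_\sigma[[V]]$, and the periodicity map $S$ satisfies
$SV=pVS$. This relation forces the image of $S$ to be finitely
generated over $W$, and the image of $S$ controls the cohomology of
$d$. The orbits play the role of the truncated de Rham--Witt complex
with its rescaled Verschiebung, used by Illusie \cite[II.2]{Il} to
prove finiteness modulo torsion. The duality rests on the self-duality
of a gluing diagram, in the spirit of the duality for $F$-gauges of
Bhatt and Lurie \cite{Bh}. We do not treat Ekedahl's K\"unneth formula.

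\medskip

Section~\ref{pre.sec} fixes the definitions and lists the known facts
about $TR$ that we use. Section~\ref{alg.sec} contains two elementary
lemmas on $W_\sigma[[V]]$-modules. Coherence is proved in
Section~\ref{fin.sec}, the results on slopes in
Section~\ref{slo.sec}, and the duality in Section~\ref{dua.sec}.

\section{Preliminaries.}\label{pre.sec}

We write $\sigma$ for the Frobenius automorphism of $W$ and $\ell(-)$
for the length of a $W$-module. Since $\sigma$ is bijective, twisting
by it preserves length and finite generation. The kernel of an
operator $f$ on a module $N$ is denoted $N[f]$, and its cokernel
$N/f$.

A graded module over the Cartier--Dieudonn\'e--Raynaud ring, or an
{\em $R$-module} for short, is a graded $W$-module $M_\bullet$ with a
$\sigma$-linear operator $F$ and a $\sigma^{-1}$-linear operator $V$
of degree $0$, and a $W$-linear operator $d$ of degree $1$, such that
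\begin{equation}\label{ray}
FV=VF=p,\qquad d^2=0,\qquad FdV=d.
\end{equation}
These relations imply $Vd=pdV$ and $dF=pFd$. Set
$\Fil^rM_n=V^rM_n+dV^rM_{n-1}$.

\begin{defn}[{\cite[I.3]{IR}}]\label{coh.def}
An $R$-module $M_\bullet$ is {\em profinite} if every $M_n/\Fil^rM_n$
has finite length and $M_n\cong\lim_rM_n/\Fil^rM_n$. It is {\em
coherent} if it is profinite, only finitely many $M_n$ are non-zero,
and the cohomology groups $H^n(M_\bullet,d)$ are finitely generated
over $W$.
\end{defn}

Let $\T$ be the circle group. By a {\em cyclotomic module} we mean a
bounded below $THH(k)$-module $E$ in $p$-typical cyclotomic spectra,
in the sense of \cite{AN}. We write $TC^-(E)=E^{h\T}$ and
$TP(E)=E^{t\T}$, and we identify $\T/C_{p^r}$ with $\T$ in the usual
way. The following facts are taken from \cite{HM}, \cite{NS},
\cite{BMS} and \cite{AN}; see also \cite[Sections 3 and 4]{AB}.

\begin{enumerate}
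\item[(a)] There is a tower of spectra $TR^r(E)$ with $\T$-action,
  $r\geq 1$, with $TR^1(E)=E$ and with limit $TR(E)$. There are
  $\T$-equivariant maps $F:TR(E)\to TR(E)^{hC_p}$ and
  $V:TR(E)_{hC_p}\to TR(E)$, induced by maps of towers that shift $r$
  by one. There are compatible equivariant cofiber sequences
\begin{equation}\label{cofib}
\begin{CD}
TR(E)_{hC_{p^r}} @>{V^r}>> TR(E) @>>> TR^r(E),
\end{CD}
\end{equation}
  and the fiber of $TR^{r+1}(E)\to TR^r(E)$ is $E_{hC_{p^r}}$.

\item[(b)] The ring spectrum $TR(k)$ is the discrete ring $W$. Hence
  all the spectra in (a) are complexes of $W$-modules with a
  $\T$-action. The map $F$ is $\sigma$-linear and the map $V$ is
  $\sigma^{-1}$-linear. Together with the operator $d$ given by the
  $\T$-action, they make $TR_\bullet(E)=\pi_\bullet TR(E)$ an
  $R$-module.

\item[(c)] There are two maps $\can,\phi:TC^-(E)\to TP(E)$, the first
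  $W$-linear and the second $\sigma$-linear. The complex
  $TR^r(E)^{h\T}$ is the limit of the zigzag
\begin{equation}\label{zigzag}
TC^-(E)\xrightarrow{\ \phi\ }TP(E)\xleftarrow{\can}TC^-(E)
\xrightarrow{\ \phi\ }\cdots\xleftarrow{\can}TC^-(E)
\end{equation}
  with $r$ copies of $TC^-(E)$. The projection $q:TR(E)\to E$ induces
  an equivalence $TR(E)^{t\T}\cong TP(E)$, and $\phi\circ q=\can\circ
  q\circ F$ on $TR(E)^{h\T}$.

\item[(d)] We have $TC^-_*(k)=W[u,v]/(uv-p)$, with $\deg u=2$ and
  $\deg v=-2$. Further, $THH_*(k)=k[u]$, $TP_*(k)=W[v^{\pm1}]$,
  $\phi(u)=v^{-1}$ and $\phi(v)=pv$. For any $E$, the map $\can$
  inverts $v$, and the cone of $v$ on $TC^-(E)$ is $E$. For
  $E=THH(\C)$, the cone of $u$ on $E$ is $HH(\C/k)$.
\end{enumerate}

\begin{defn}
A cyclotomic module $E$ is {\em of finite type} if every $\pi_nE$ is
finite-dimensional over $k$. In this case, $h_n$ denotes the dimension
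of the $n$-th homotopy group of the cone of $u$ on $E$.
\end{defn}

The long exact sequence of the cone gives $\dim\pi_nE\leq
\dim\pi_{n-2}E+h_n$, so that
\begin{equation}\label{bok}
\dim\pi_nE\leq\sum_{j\geq0}h_{n-2j}.
\end{equation}
By the same estimate, $THH(\C)$ is of finite type whenever it is
bounded below and all the spaces $HH_n(\C/k)$ are
finite-dimensional. This applies to perfect modules over a
finite-dimensional algebra, and to perfect complexes on a proper
scheme.

For a smooth and proper DG category $\C$, we use two more facts.

\begin{enumerate}
\item[(e)] $THH(\C)$ is a perfect $THH(k)$-module, hence of finite
  type, and $TR_n(\C)=0$ for $n\gg0$ (\cite{BM}, \cite[Corollary
    5]{AN}).

\item[(f)] $TC^-$ is a symmetric monoidal functor from smooth and
  proper DG categories to perfect $TC^-(k)$-modules. In particular,
  $TC^-(\C^{op})$ is dual to $TC^-(\C)$. Each of the maps $\can$,
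  $\phi$ induces a monoidal equivalence
$$
TC^-(\C)\otimes_{TC^-(k)}TP(k)\cong TP(\C),
$$
  the tensor product being taken along the corresponding map for $k$
  (\cite{BM}, \cite{AMN}).
\end{enumerate}

\section{Modules over $W_\sigma[[V]]$.}\label{alg.sec}

Let $\Lambda=W_\sigma[[V]]$ be the ring of power series in $V$ with
the rule $Va=\sigma^{-1}(a)V$. It is a complete Noetherian local ring,
and $p$ is central in it. Finitely generated $\Lambda$-modules are
separated and complete both $V$-adically and $p$-adically.

\begin{defn}
A $W$-module is {\em small} if it is finitely generated. A finitely
generated $\Lambda$-module $N$ is {\em moderate} if $p^aN$ is small
for some $a\geq0$. It is {\em admissible} if moreover $V$ is bijective
on $N\otimes K$.
\end{defn}

Moderate modules are closed under submodules, quotients and
extensions, and so are admissible modules.

Let $N$ be admissible. Then $N/V$ and $N[V]$ are small and torsion,
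hence of finite length. We set
$$
\chi(N)=\ell(N/V)-\ell(N[V]),\qquad \rho(N)=\chi(N)-\deg(N),
$$
where $\deg(N)$ is the sum of the slopes of $V$ on $N\otimes K$. That
is, $\deg(N)=\ell(L/VL)$ for any $V$-stable lattice $L\subset
N\otimes K$.

\begin{lemma}\label{rho.le}
The function $\rho$ is additive on admissible modules and vanishes on
small ones. For an admissible $N$, the lengths $\ell(N[V^r])$ are
bounded, and $\ell(N/V^r)=r\chi(N)+\ell(N[V^r])$.
\end{lemma}

\begin{proof}
Both $\chi$ and $\deg$ are additive. They both vanish on modules of
finite length, and they agree on small torsion-free modules. The
submodules $N[V^r]$ have finite length and form an ascending chain,
which stabilizes. The last formula is the additivity of the index
under composition.
\end{proof}

The next statement is classical in the theory of formal groups.

\begin{lemma}\label{dieu.le}
Let $N$ be a finitely generated $\Lambda$-module with a
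$\sigma$-linear operator $F$ such that $FV=VF=p$. Then $N$ is
moderate.
\end{lemma}

\begin{proof}
The chain $N[p^a]$ stabilizes, so we may assume that $N$ has no
$p$-torsion. Then $F$ and $V$ are injective. The module $N/V$ is small
and killed by $p$, so it has finite length. Apply the snake lemma to
$V$ acting on
$$
\begin{CD}
0 @>>> N @>{F}>> N @>>> N/F @>>> 0.
\end{CD}
$$
We find that the kernel and the cokernel of $V$ on $N/F$ have the same
length. Now $N/F$ is a finitely generated $\Lambda/p$-module, so its
$V$-power torsion has finite length. On the quotient by this torsion,
$V$ is injective and of index zero, hence surjective, and the quotient
vanishes by Nakayama's lemma. So $N/F$ has finite length. Then so does
$N/p=N/FV$, and $N$ is small by $p$-adic completeness.
\end{proof}

\section{Finiteness.}\label{fin.sec}

Fix a cyclotomic module $E$ of finite type, and set
$$
M_n=TR_n(E),\qquad Q_n=M_n/dM_{n-1},\qquad
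C_n=\pi_n\bigl(TR(E)_{h\T}\bigr).
$$

By (a), $TR^r(E)$ is an iterated extension of the spectra
$E_{hC_{p^i}}$, $i<r$. So its homotopy groups have finite length, and
$M_n=\lim_rTR^r_n(E)$. If $\pi_iE=0$ for $i<n$, then $M_i=C_i=0$ for
$i<n$.

With the inverse limit topology, $M_n$ is a pseudocompact $W$-module,
and $F$, $V$, $d$ are continuous. Recall that a continuous semilinear
map of pseudocompact modules has closed image, and that a closed
submodule of finite colength is open. By \eqref{cofib}, $V^rM_n$ maps
to zero in $TR^r_n(E)$. Therefore power series in $V$ converge on
$M_n$, and $M_n$ is a $\Lambda$-module. For every $r\geq0$, the
submodule $F^rdM_{n-1}$ is closed, and it is $V$-stable by
\eqref{ray}. So it is a $\Lambda$-submodule. In particular, $Q_n$ is a
$\Lambda$-module.

Since $(TR(E)_{hC_p})_{h(\T/C_p)}=TR(E)_{h\T}$, the map $V$ induces a
$\sigma^{-1}$-linear endomorphism of $TR(E)_{h\T}$. We denote it by
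the same letter. By \eqref{cofib}, the cone of its $r$-th power is
$TR^r(E)_{h\T}$, so we have exact sequences
\begin{equation}\label{C.V}
0\longrightarrow C_n/V^r\longrightarrow
\pi_n\bigl(TR^r(E)_{h\T}\bigr)\longrightarrow
C_{n-1}[V^r]\longrightarrow0.
\end{equation}
We also have the Gysin sequence of the $\T$-action,
\begin{equation}\label{gysin}
\begin{CD}
C_{n-1} @>{B}>> M_n @>{I}>> C_n @>{S}>> C_{n-2} @>{B}>> M_{n-1},
\end{CD}
\end{equation}
in which all the maps are $W$-linear and $BI=d$.

\begin{lemma}\label{orb.le}
Each $C_n$ is a finitely generated $\Lambda$-module, and $C_n/V^r$ has
finite length for every $r$. The map $I$ is $\Lambda$-linear, and
\begin{equation}\label{SV}
SV=pVS.
\end{equation}
\end{lemma}

\begin{proof}
The middle term of \eqref{C.V} has finite length by the homotopy orbit
spectral sequence, hence so does $C_n/V^r$. The tower $TR^r(E)$ is
uniformly bounded below and $B\T$ has finite skeleta, so homotopy
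orbits commute with the limit of this tower. Thus the composition
$$
C_n\longrightarrow\lim_rC_n/V^r\hookrightarrow
\lim_r\pi_n\bigl(TR^r(E)_{h\T}\bigr)
$$
is bijective. It follows that $C_n$ is $V$-adically separated and
complete. So it is a $\Lambda$-module, generated by any lifts of
generators of $C_n/V$. The map $I$ commutes with $W$ and $V$, and its
target is $V$-adically separated, so it is $\Lambda$-linear.

The map $S$ is the cap product with the generator of $H^2(B\T,\Z)$.
Let $S'$ be the same operator for the group $\T/C_p$ acting on
$TR(E)_{hC_p}$. As $V$ is an equivariant map of complexes, we have
$SV=VS'$. The generator of $H^2(B(\T/C_p),\Z)$ pulls back to $p$ times
the generator of $H^2(B\T,\Z)$, so $S'=pS$.
\end{proof}

Since $d=FdV$, the submodules $F^rdM_{n-1}\subset M_n$ increase with
$r$. Denote their union by $B^\infty_n$.

\begin{prop}\label{key}
For every $n$, the $W$-module $S(C_n)$ is small, and the
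$\Lambda$-modules $Q_n$ and $C_n$ are moderate.
\end{prop}

\begin{proof}
All these modules vanish for $n\ll0$, and we use induction on $n$.

Choose $a$ such that $p^aC_{n-2}$ is small. By \eqref{SV},
$$
S(V^aC_n)\subset p^aC_{n-2},
$$
and $C_n/V^a$ has finite length. So $S(C_n)$ is small.

By \eqref{gysin}, the kernel of $I:M_n\to C_n$ is $B(C_{n-1})$, while
$dM_{n-1}$ is the image under $B$ of the kernel of $S$ on
$C_{n-1}$. We obtain an exact sequence
\begin{equation}\label{Q.C}
S(C_{n-1})\longrightarrow Q_n\xrightarrow{\ I\ }C_n\longrightarrow
S(C_n)\longrightarrow0.
\end{equation}
Thus the $\Lambda$-linear map $I:Q_n\to C_n$ has small kernel and
small cokernel. Since $\Lambda$ is Noetherian, $Q_n$ is finitely
generated over $\Lambda$.

Consequently the chain of submodules $F^rdM_{n-1}/dM_{n-1}$ of $Q_n$
stabilizes, and $B^\infty_n=F^rdM_{n-1}$ for some $r$. The module
$B^\infty_n/dM_{n-1}$ is killed by $V^r$, because $V^rF^r=p^r$. So it
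is finitely generated over $\Lambda/V^r$, hence small. The operator
$F$ acts on $M_n/B^\infty_n$, and this quotient is moderate by
Lemma~\ref{dieu.le}. Hence $Q_n$ is moderate, and by \eqref{Q.C}, so
is $C_n$.
\end{proof}

\begin{theorem}\label{main}
Let $E$ be a cyclotomic module of finite type.
\begin{enumerate}
\item The $R$-module $M_\bullet=TR_\bullet(E)$ is profinite, and every
  $H^n(M_\bullet,d)$ is finitely generated over $W$.
\item For every $n$, there is an $a$ such that $p^adM_n=0$ and
  $p^aM_n$ is finitely generated over $W$.
\item The slopes of $F$ on $M_n\otimes K$ lie in $[0,1)$.
\end{enumerate}
In particular, for every smooth and proper DG category $\C$ over $k$,
the $R$-module $TR_\bullet(\C)$ is coherent.
\end{theorem}

\begin{proof}
The module $Q_n/V^r$ is small by Proposition~\ref{key}, and it is
killed by $p^r=V^rF^r$. So it has finite length. The exact sequence
$$
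Q_{n-1}/V^r\xrightarrow{\ d\ }M_n/\Fil^rM_n\longrightarrow
Q_n/V^r\longrightarrow0
$$
shows that $\Fil^rM_n$ has finite colength. It is closed, hence open,
and it maps to zero in $TR^r_n(E)$. Therefore the filtration $\Fil$
defines the topology of $M_n$, and $M_\bullet$ is profinite.

The group $H^n(M_\bullet,d)$ is the kernel of $d=BI$ on $Q_n$. So $I$
maps it into the kernel of $B$ on $C_n$. This kernel is
$S(C_{n+2})$, which is small. The kernel of $I$ on $Q_n$ is also
small, by \eqref{Q.C}. This proves (1).

Choose $a$ such that $L=p^aQ_n$ is small. The $\Lambda$-module $L/p$
has finite length, so $V^bL\subset pL$ for some $b$. Hence for $x\in
p^aM_n$ and $j\geq1$, we have $V^{bj}x\in p^jM_n+dM_{n-1}$, and
$$
dx=F^{bj}dV^{bj}x\in p^jM_{n+1}.
$$
As $M_{n+1}$ is $p$-adically separated, $dx=0$. The same argument
shows that $dM_{n-1}$ is killed by a power of $p$. So after increasing
$a$, the module $p^aM_n$ is small. This proves (2).

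The image of $M_n$ in $M_n\otimes K=Q_n\otimes K$ is a lattice stable
under $F$ and $V$, and we have just seen that $V$ is topologically
nilpotent on it. This gives (3). The last claim follows from (1) and
(e).
\end{proof}

We can now copy the definition of domino numbers from \cite{IR}. Let
$Z^\infty_n\subset M_n$ be the set of all $x$ such that $dV^rx=0$ for
every $r\geq0$.

\begin{defn}
The $n$-th {\em domino number} of $E$ is
$$
t_n=\dim_kM_n/(Z^\infty_n+VM_n).
$$
We denote by $\Sigma_n$ the multiset of slopes of $F$ on $M_n\otimes
K$.
\end{defn}

\begin{lemma}\label{dom.le}
The modules $Q_n$ and $C_n$ are admissible, and
$t_n=\rho(Q_n)=\rho(C_n)$. The module $M_n$ is small if and only if
$t_n=t_{n-1}=0$.
\end{lemma}

\begin{proof}
The operator $V$ is bijective on $Q_n\otimes K=M_n\otimes K$, since
$FV=VF=p$. It is surjective, hence bijective, on $C_n\otimes K$, since
$C_n/V$ has finite length. So both modules are admissible, and
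$\rho(Q_n)=\rho(C_n)$ by \eqref{Q.C} and Lemma~\ref{rho.le}.

The submodule $Z^\infty_n$ is closed and $V$-stable. The quotient
$Z^\infty_n/dM_{n-1}$ lies in $H^n(M_\bullet,d)$, so it is small. Thus
$\rho(Q_n)=\rho(D)$, where $D=M_n/Z^\infty_n$. The module $D$ is
torsion by Theorem~\ref{main}~(2), and $V$ is injective on it because
$d=FdV$. Hence $\rho(D)=\ell(D/V)=t_n$.

If $t_n=0$, then $D=0$, that is, $dM_n=0$. So $t_n=t_{n-1}=0$ implies
that $M_n=H^n(M_\bullet,d)$ is small. Conversely, if $M_n$ is small,
then so are $Q_n$ and $dM_{n-1}$. Then $Q_{n-1}$ is small too, and
$t_n=t_{n-1}=0$.
\end{proof}

Here is a consequence for topological cyclic homology. It complements
the result of \cite{AMN} over finite fields.

\begin{corr}
Let $k$ be algebraically closed, and let $E$ be of finite type. Then
$TC_n(E)$ is an extension of a finitely generated $\Z_p$-module by a
group killed by a power of $p$. If $t_{n-1}=0$, then $TC_n(E)$ is
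finitely generated over $\Z_p$.
\end{corr}

\begin{proof}
The spectrum $TC(E)$ is the fiber of $F-1$ on $TR(E)$. The identity
$dx=(F-1)d\bigl(\sum_{i\geq1}V^ix\bigr)$ shows that $F-1$ is
surjective on $B^\infty_n$. The group $B^\infty_n$ is killed by a
power of $p$, and it vanishes if $t_{n-1}=0$.

It remains to show that on $N=M_n/B^\infty_n$, the map $F-1$ is
surjective, with kernel finitely generated over $\Z_p$. As $k$ is
algebraically closed, this holds for any small module with a
$\sigma$-linear operator. Choose $a$ such that $p^aN$ is small. The
$V$-power torsion of $N/p^a$ is small as well. On the quotient of
$N/p^a$ by this torsion, $V$ is injective and $V^aF^a=0$. So $F$ is
nilpotent there, and $F-1$ is bijective.
\end{proof}

\section{Slopes.}\label{slo.sec}

Let $\C$ be smooth and proper, and let $n$ be an integer such that
$HH_i(\C/k)=0$ for $i<n$. Then $THH_i(\C)=TR_i(\C)=0$ for $i<n$. For
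any spectrum $Y$ with a $\T$-action, we have the norm sequence
\begin{equation}\label{norm}
\Sigma Y_{h\T}\longrightarrow Y^{h\T}\longrightarrow Y^{t\T}.
\end{equation}
It shows that $\can:TC^-_n(\C)\to TP_n(\C)$ is bijective. So $TP_n(\C)$
carries the $\sigma$-linear operator $\Phi=\phi\circ\can^{-1}$.

\begin{theorem}\label{slope}
For every $j\geq0$, the part of $(TP_n(\C)\otimes K,\Phi)$ with slopes
in $[j,j+1)$ is isomorphic to $(TR_{n+2j}(\C)\otimes K,\,p^jF)$. There
are no other slopes.
\end{theorem}

\begin{proof}
By \eqref{norm} and (c), we have $\pi_n(TR(\C)^{h\T})\cong TP_n(\C)$,
and this isomorphism takes $F$ to $\Phi$. The Postnikov filtration of
$TR(\C)$ is finite by (e). It gives a spectral sequence
$$
H^{2j}(B\T,M_m)=M_m\ \Longrightarrow\ \pi_{m-2j}(TR(\C)^{h\T}).
$$
The map $F$ amounts to a self-map of $TR(\C)$ which is equivariant
with respect to the $p$-th power map of $\T$. So it acts on the
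spectral sequence, and it acts on $H^{2j}(B\T,M_m)$ as $p^jF$. After
tensoring with $K$, this term has slopes in $[j,j+1)$, by
Theorem~\ref{main}. All the differentials change $j$ and commute with
Frobenius, so they vanish after tensoring with $K$. The claim follows.
\end{proof}

\begin{theorem}\label{polygon}
For any cyclotomic module $E$ of finite type and any $n$,
\begin{equation}\label{ineq}
t_n+\sum_{j\geq 0}\ \sum_{\lambda\in\Sigma_{n-2j}}(j+1-\lambda)
\ \leq\ \sum_{j\geq 0}(j+1)h_{n-2j}.
\end{equation}
Equality holds for all $n$ if $E=THH(\C)$ with $\C$ smooth and proper,
and
\begin{equation}\label{MO}
\dim_KTP_0(\C)\otimes K+\dim_KTP_1(\C)\otimes K=\sum_mh_m.
\end{equation}
\end{theorem}

\begin{proof}
The operator $V$ acts on the homotopy orbit spectral sequence
$$
H_{2j}(B\T,M_m)=M_m\ \Longrightarrow\ C_{m+2j},
$$
and it acts on $H_{2j}(B\T,M_m)$ as $p^jV$. After tensoring with $K$,
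its slopes on this term are the numbers $j+1-\lambda$,
$\lambda\in\Sigma_m$. They lie in $(j,j+1]$. As above, the spectral
sequence degenerates after tensoring with $K$, so the double sum in
\eqref{ineq} equals $\deg(C_n)$. By Lemma~\ref{dom.le}, the left-hand
side of \eqref{ineq} is therefore $\chi(C_n)$. Now \eqref{C.V} and
\eqref{bok} give
\begin{equation}\label{chain}
\chi(C_n)\leq\ell(C_n/V)\leq\ell(\pi_nE_{h\T})
\leq\sum_{i\geq0}\dim\pi_{n-2i}E\leq\sum_{j\geq0}(j+1)h_{n-2j}.
\end{equation}

Assume \eqref{MO}, and let $h=\sum_mh_m$. We first show that
$N=TC^-_*(\C)$ is free over $A=W[u,v]/(uv-p)$. By (f) and \eqref{MO},
$N$ is a finitely generated graded module of rank $h$. So $N/v$ has
rank at least $h$ over $A/v=k[u]$. But $N/v$ embeds into $\pi_*E$, and
$\pi_*E$ is generated over $k[u]$ by at most $h$ elements, since
$(\pi_*E)/u$ embeds into $HH_*(\C/k)$. Therefore $\pi_*E$ and $N/v$
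are free of rank $h$. By the graded Nakayama lemma, $N$ is generated
by $h$ homogeneous elements, so it is free. By (d), exactly $h_m$ of
its basis elements have degree $m$.

It follows that $\can$ is injective. By \eqref{norm}, $\pi_nE_{h\T}$
is then the cokernel of $\can$ in degree $n+2$. A basis element of
degree $n-2j$, $j\geq0$, contributes $W/p^{j+1}$ to this cokernel,
because $u^{j+1}=p^{j+1}v^{-j-1}$. The other basis elements contribute
nothing. So $\ell(\pi_nE_{h\T})=\sum_j(j+1)h_{n-2j}$.

Finally, $TP(\C)\cong TR(\C)^{t\T}$, so the surjection
$TP_{n+2}(\C)\to\pi_nE_{h\T}$ factors through $C_n$. By \eqref{C.V},
we get $C_n/V\cong\pi_nE_{h\T}$ and $C_{n-1}[V]=0$ for all $n$. Thus
every step of \eqref{chain} is an equality.
\end{proof}

\begin{corr}
In the situation of Theorem~\ref{slope}, the Newton polygon of
$(TP_n(\C)\otimes K,\Phi)$ lies on or above the polygon that has slope
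$j$ with multiplicity $h_{n+2j}$, $j\geq0$.
\end{corr}

\begin{proof}
Let $\mu$ run over the slopes of $\Phi$, and write $x_+=\max(x,0)$. By
Theorem~\ref{slope}, the inequality \eqref{ineq} in degree $n+2s-2$
gives
$$
\sum_\mu(s-\mu)_+\leq\sum_{j\geq0}(s-j)_+\,h_{n+2j}
$$
for every integer $s$. As functions of $s$, the left-hand side is
convex, and the right-hand side is linear between consecutive
integers. So the inequality holds for all real $s$. The two polygons
are the Legendre transforms of its two sides.
\end{proof}

\section{Duality.}\label{dua.sec}

In this section, $\C$ is smooth and proper. For a complex $Y$ of
$W$-modules, we write $Y^*=\RHom_W(Y,W)$, and $Y/p^a$ denotes the cone
of $p^a$. Set $X_r(\C)=TR^r(\C)^{h\T}$. The domino numbers can be read
off from the growth of these complexes.

\begin{lemma}\label{growth}
For any $m$ and all sufficiently large $a$,
$$
\lim_{r\to\infty}\frac1r\,\ell\bigl(\pi_m(X_r(\C)/p^a)\bigr)
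=t_{m-1}+t_{m-2}.
$$
\end{lemma}

\begin{proof}
By \eqref{cofib} and (c), $TR^r(\C)^{t\T}\cong TP(\C)$ for every
$r$. Indeed, (c) says that the Tate construction for $\T$ kills
$TR(\C)_{hC_p}$, and the Tate orbit lemma of \cite{NS} gives the same
for $TR(\C)_{hC_{p^r}}$. The homotopy groups of $TP(\C)/p^a$ have
finite length. So by \eqref{norm}, the length in question differs from
$\ell(\pi_n(TR^r(\C)_{h\T}/p^a))$, $n=m-1$, by an amount bounded in
$r$.

Let $C'_i=\pi_i(TR(\C)_{h\T}/p^a)$. This is an extension of
$C_{i-1}[p^a]$ by $C_i/p^a$, hence an admissible torsion
$\Lambda$-module. If $p^aC_n$ and $p^aC_{n-1}$ are small, then by
Lemmas~\ref{rho.le} and~\ref{dom.le},
$$
\chi(C'_n)=\rho(C'_n)=\rho(C_n)+\rho(C_{n-1})=t_n+t_{n-1}.
$$
As in \eqref{C.V}, the length of $\pi_n(TR^r(\C)_{h\T}/p^a)$ is
$\ell(C'_n/V^r)+\ell(C'_{n-1}[V^r])$. By Lemma~\ref{rho.le}, this is
$r\chi(C'_n)$ plus a bounded term.
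\end{proof}

The homotopy groups of $TC^-(k)$ and $TP(k)$ are free over $W$. So a
$W$-linear map from either complex to $W$ is determined up to homotopy
by its effect on $\pi_0$. Let $\eps:TP(k)\to W$ be the map which is
the identity on $\pi_0$. It induces an equivalence $TP(k)\cong
TP(k)^*$. By (f), the pairing with $\C^{op}$ followed by $\eps$ then
gives an equivalence
\begin{equation}\label{TP.dual}
TP(\C)\cong TP(\C^{op})^*.
\end{equation}
Let $\sigma_*$ denote restriction of scalars along $\sigma$. Using
\eqref{TP.dual}, we view the duals of the maps $\can$ and $\phi$ for
$\C^{op}$ as $W$-linear maps $\can^*$ and $\phi^*$ defined on $TP(\C)$
and $\sigma_*TP(\C)$.

\begin{lemma}\label{square}
There is a cofiber sequence
$$
\begin{CD}
TC^-(\C) @>{(\can,\phi)}>> TP(\C)\oplus\sigma_*TP(\C)
@>{\can^*-\phi^*}>> TC^-(\C^{op})^*.
\end{CD}
$$
\end{lemma}

\begin{proof}
Let $A=TC^-(k)$. Let $A_0$ and $A_1$ be the ring $TP(k)$ regarded as
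an $A$-algebra via $\can$ and $\phi$ respectively. They carry the
$W$-linear functionals $\eps_0=\eps$ and
$\eps_1=\sigma^{-1}\eps$. The restrictions of $\eps_0$ and $\eps_1$ to
$A$ agree on $\pi_0$, and we fix a homotopy between them. For a
perfect $A$-module $L$ with dual $L^\vee$, the evaluation pairing now
gives a commutative square
$$
\begin{CD}
L @>>> L\otimes_AA_0\\
@VVV @VV{\eps_0}V\\
L\otimes_AA_1 @>{\eps_1}>> (L^\vee)^*
\end{CD}
$$
of exact functors of $L$. By (f), the lemma says that this square is
cocartesian for $L=TC^-(\C)$. Since $L$ is perfect, it suffices to
check this for $L=A$.

In that case, each corner has homotopy groups $W$ in even degrees and
$0$ in odd degrees. We use (d). In degree $2j\geq0$, both vertical
maps are bijective: $\phi(u^j)=v^{-j}$, and $v^{-j}\in A_0$ pairs with
$v^j\in A$ to $1$. In degree $-2j\leq0$, both horizontal maps are
bijective: $\can(v^j)=v^j$, and $v^j\in A_1$ pairs with $u^j\in A$ to
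$1$. So in every degree, the square yields a short exact sequence of
homotopy groups.
\end{proof}

The two ends of the zigzag \eqref{zigzag} have the unused maps $\can$
and $\phi$. They define a map from $X_r(\C)$ to a sum of two copies of
$TP(\C)$. Let $Y_r(\C)$ be its fiber.

\begin{lemma}\label{glue}
We have $X_r(\C^{op})^*\cong\Sigma Y_r(\C)$.
\end{lemma}

\begin{proof}
Apply $\sigma^i_*$ to the sequence of Lemma~\ref{square}, for $0\leq
i<r$, and write the result as $N_i\to P_i\oplus P_{i+1}\to D_i$. Let
$\Pi=\bigoplus_{i=0}^{r-1}(P_i\oplus P_{i+1})$. Each of
$P_1,\dots,P_{r-1}$ occurs in $\Pi$ twice, and we embed it
diagonally. We compute the cone of the map
$$
\bigoplus_{i=0}^{r-1}N_i\ \oplus\ \bigoplus_{i=1}^{r-1}P_i
\longrightarrow\Pi
$$
in two ways.

If we first divide by the second summand, we get the cone of a map
$\bigoplus_iN_i\to\bigoplus_{i=0}^rP_i$. Up to signs, its components
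are the differences $\can-\phi$ and the two unused maps. So this cone
is $\Sigma Y_r(\C)$.

If we first divide by the first summand, we get the cone of
$\can^*-\phi^*:\bigoplus_{i=1}^{r-1}P_i\to\bigoplus_iD_i$. This is the
dual of the limit of the zigzag \eqref{zigzag} for $\C^{op}$.
\end{proof}

\begin{theorem}\label{dual}
For a smooth and proper DG category $\C$, we have $t_n=t_{-n-4}$ for
every $n$.
\end{theorem}

\begin{proof}
Reversing the orientation of the circle identifies
$TR_\bullet(\C^{op})$ with $TR_\bullet(\C)$. This preserves $F$ and
$V$ and changes the sign of $d$. So $\C$ and $\C^{op}$ have the same
domino numbers.

The ring $W/p^a$ is self-injective, so Lemma~\ref{glue} gives
$$
\ell\bigl(\pi_m(X_r(\C^{op})/p^a)\bigr)=
\ell\bigl(\pi_{-m-1}(Y_r(\C)/p^a)\bigr).
$$
Replacing $Y_r(\C)$ by $X_r(\C)$ changes the right-hand side by an
amount bounded in $r$. By Lemma~\ref{growth}, we get
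$$
t_{m-1}+t_{m-2}=t_{-m-2}+t_{-m-3}
$$
for every $m$. Thus the numbers $\delta_n=t_n-t_{-n-4}$ satisfy
$\delta_{n}=-\delta_{n-1}$. By (e), they vanish for $n\gg0$, so they
all vanish.
\end{proof}

The following statement extends \cite[Proposition 4.5~(1)]{AB} from
smooth proper schemes of dimension $e$ to DG categories.

\begin{corr}
Let $\C$ be smooth and proper, with $HH_i(\C/k)=0$ for $|i|>e$. Then
$t_n=0$ unless $-e\leq n\leq e-4$, and $TR_n(\C)$ is finitely
generated over $W$ for $n\geq e-2$. If $e\leq1$, then all the groups
$TR_n(\C)$ are finitely generated.
\end{corr}

\begin{proof}
For $n<-e$, we have $TR_n(\C)=0$, hence $t_n=0$. Now apply
Theorem~\ref{dual} and Lemma~\ref{dom.le}.
\end{proof}

\begin{exa}
Let $\C$ be the category of perfect complexes on a supersingular K3
surface. Then $h_{\pm2}=1$, $h_0=22$, and \eqref{MO} holds. The
multiset $\Sigma_0$ consists of $24$ zeros, and the other $\Sigma_n$
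are empty. The equality in \eqref{ineq} gives $t_{-2}=1$, and $t_n=0$
for $n\neq-2$. This is the classical domino $H^2(W\mathcal{O})\to
H^2(W\Omega^1)$, and $-2$ is the fixed point of the symmetry in
Theorem~\ref{dual}.
\end{exa}

\end{document}
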